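\documentclass[12pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{COROLLARY}{Corollary}[section]
\newtheorem{LEMMA}{Lemma}[section]
\newtheorem{DEFINITION}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\inlinesubsection}[1]{\medskip\noindent\refstepcounter{subsection}\textbf{\thesubsection\ #1. }}
\DeclareMathOperator{\riem}{Rm}
\DeclareMathOperator{\ric}{Ric}
\newcommand{\R}{\mathbb R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title{\textbf{Smooth rectifiability of the singular set of Type I Ricci flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that every stratum of the singular set of a closed type--I Ricci flow is $C^\infty$--rectifiable, in all dimensions and for all singularity models. For each finite order of differentiability, the part of the $k$--th stratum left uncovered has Hausdorff dimension at most $k-1$. The proof carries families of approximate translations from one scale to the next and controls their growth by polynomial interpolation. It needs neither a \L ojasiewicz inequality nor uniqueness of tangent flows.
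\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq3$ and let $g(t)$, $t\in[-2,0)$, solve the Ricci flow equation
\[
\frac{\partial g}{\partial t}=-2\ric_{g(t)}.
\]
The flow is of type--I if, for some constant $C_I$,
\begin{equation}\label{typeI}
|\riem|\leq \frac{C_I}{|t|}\qquad\text{on } M\times[-2,0).
\end{equation}
A tangent flow at $x\in M$ is a smooth limit of $(M,r_i^{-2}g(r_i^2t),x)$ with $r_i\to0$. By Naber \cite{Nab}, Enders--M\"uller--Topping \cite{EMT} and Mantegazza--M\"uller \cite{MM}, tangent flows are induced by gradient shrinking solitons, and they are non--flat exactly at the singular points. The singular set is therefore filtered by the strata
\[
\cS^0\subset\dots\subset\cS^{n-2},\qquad \cS^k=\{x \mid \text{no tangent flow at $x$ splits off }\R^{k+1}\}.
\]

The size of these sets was studied by Gianniotis \cite{Gia} and, for general flows, by Bamler \cite{Bam} and Fang--Li \cite{FL1}. Gianniotis--Leskas \cite{GL} proved an $L^1$ curvature bound under \eqref{typeI} by analysing the top stratum, and proposed as the next goal the structure of the whole singular set, with no restriction on the models. Fang--Li proved that the cylindrical strata are rectifiable, as are all strata in dimension four \cite{FL2}, and then treated a class of generalized cylinders \cite{FL3}. Li \cite{Li} constructed bi--Lipschitz heat coordinates on the strata modeled on products of $\R^k$ with any closed positive Einstein manifold, and deduced the $L^1$ bound for every closed flow. The results of \cite{FL2,FL3,Li} do not assume \eqref{typeI}. They give regularity of first order, and they use specific knowledge of the models. A general model, however, has a noncompact cross--section about which little is known, and it is not known to be independent of the sequence $r_i$.

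In this paper we show that under \eqref{typeI} all the strata are rectifiable to infinite order.

To make sense of this we need smooth functions at the singular time. For a mean curvature flow one would use the ambient coordinates, which solve the heat equation on the flow. We use all solutions of the heat equation. Call a function or a map $v$ \emph{caloric} if $\partial_tv=\Delta_{g(t)}v$ on $M\times[t_0,0)$ for some $t_0<0$. It has a uniform limit $\bar v$ as $t\to0$. There is a natural pseudometric $D$ on $M$, for which $D(x,z)$ is comparable to the least $r$ with $d_{g(-r^2)}(x,z)\lesssim r$; see Section \ref{prelim}. The associated compact metric space $M_0$ is the final time slice of the flow. The strata descend to $M_0$, and each $\bar v$ descends to a Lipschitz function on it. Hausdorff measure and dimension always refer to $D$.

\begin{DEFINITION}
Let $1\leq J\leq\infty$. A compact set $\mathcal K\subset M_0$ is a \emph{$k$--dimensional $C^J$ patch} if there is a caloric map $\phi$ into $\R^k$ such that $\bar\phi|_{\mathcal K}$ is bi--Lipschitz and, for every caloric function $v$, there is $F\in C^J(\R^k)$ with $\bar v=F\circ\bar\phi$ on $\mathcal K$.
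\end{DEFINITION}

In particular, along a $C^\infty$ patch the conjugate heat kernel based at the singular time is a smooth function of its base point.

\begin{theorem}\label{main}
Let $(M,g(t))_{t\in[-2,0)}$ be a closed Ricci flow satisfying \eqref{typeI} and let $1\leq k\leq n-2$.
\begin{enumerate}
\item There is a set $Z^k\subset M_0$ with $\dim_{\mathcal H}Z^k\leq k-1$ such that, for every $J<\infty$, the set $\cS^k\setminus Z^k$ is covered by countably many $k$--dimensional $C^J$ patches.
\item Up to an $\mathcal H^k$--null set, $\cS^k$ is covered by countably many $k$--dimensional $C^\infty$ patches.
\end{enumerate}
\end{theorem}

\begin{COROLLARY}\label{cor}
For every caloric map $\Phi$ into a Euclidean space, $\bar\Phi(\cS^k)$ is covered, up to an $\mathcal H^k$--null set, by countably many smooth $k$--dimensional submanifolds.
\end{COROLLARY}

We also obtain a polynomial rate for the splitting of the flow, although we have no rate of convergence, or even convergence, for the cross--section.

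\begin{theorem}\label{rate}
Let $x\in\cS^k\setminus Z^k$. Then every tangent flow at $x$ splits off $\R^k$. Moreover, there is a caloric map $\phi$ into $\R^k$ with the following property. For every $\epsilon>0$ there is $C$ such that, for all $t$ close to $0$, there are vector fields $V_1,\dots,V_k$ on $M$ with $|V_\alpha|_{g(t)}\leq2$,
\[
\big|\big(d\phi_{\alpha'}(V_\alpha)\big)^{-1}\big|(x,t)\leq C,\qquad
|\Lie_{V_\alpha}g(t)|\leq C|t|^{-\epsilon}\exp\Big(\frac{d_{g(t)}(\cdot,x)}{\sqrt{|t|}}\Big).
\]
\end{theorem}

For comparison, the splitting of the tangent flows by itself only gives $|\Lie_{V_\alpha}g|=o(|t|^{-1/2})$.

Both theorems follow from the expansion Theorem \ref{expansion}. Its proof follows a $k$--parameter family of diffeomorphisms which moves $x$ by a distance $\rho$ and hardly changes the geometry at a much smaller scale $r$. The derivatives of the metric along the family solve a triangular system of Lichnerowicz heat equations. When $r$ is replaced by $\theta r$ they grow at most like $\theta^{-2C_0}$, where $C_0$ does not depend on their order (Lemma \ref{transport}). Replacing $\rho$ by $\theta^{\epsilon}\rho$ compensates for this growth in the derivatives of high order. What remains is a polynomial in the parameters. If a parameter moves $x$ near another singular point, the value of this polynomial compares two solitons, and so it does not grow after a change of gauge (Lemma \ref{jacobi}). Sufficiently many such parameters control the whole polynomial (Lemma \ref{step}). Outside a set of dimension $k-1$ they are available at a positive fraction of the scales (Lemma \ref{dimension}), and iteration makes $r$ an arbitrarily high power of $\rho$.

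The use of high derivatives to reduce exponential growth to a question about polynomials comes from Yomdin's work on smooth dynamics \cite{Y1}, and the interpolation inequality we use is a qualitative form of his Remez inequality for discrete sets \cite{Y2}. Approximate Killing fields are evolved by a heat equation as in Brendle \cite{Bre}, and scales are counted as in Cheeger--Naber \cite{CN}. Nondegeneration of splitting maps is the route to rectifiability in Cheeger--Jiang--Naber \cite{CJN} and in \cite{FL2,Li}. Here it is a by--product of the iteration.

Higher regularity of singular sets has been studied for other equations when the blow--ups are explicit. For cylindrical singularities of mean curvature flow, the Lipschitz regularity of Colding--Minicozzi \cite{CM} was improved to $C^{2,\alpha}$, outside a set of dimension $k-1$, by Sun--Wang--Xue \cite{SWX}. Smoothness outside a lower dimensional set was proved for the Stefan problem by Figalli--Ros-Oton--Serra \cite{FRS} and for the obstacle problem by Franceschini--Zato\'n \cite{FZ}. These proofs expand the solution around its unique blow--up, whereas we only compare the flow with its own translates. On the other hand, our proof needs \eqref{typeI} to bound the growth of solutions of the Lichnerowicz heat equation, so it does not apply to type--II flows. It also gives no information on $Z^k$ beyond its dimension.

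\section{Preliminaries}\label{prelim}

In this section we collect the basic estimates and fix the notation. The flow and the integer $k$ are fixed, and all constants may depend on them.

\inlinesubsection{Caloric functions}
For $r\in(0,1]$ let $g_r=r^{-2}g(-r^2)$, with distance $d_r$ and balls $B_r(x,R)$. By \eqref{typeI}, Shi's estimates and Perelman's noncollapsing theorem \cite{Per}, the metrics $g_r$ have uniformly bounded geometry. The metrics $g_r$ and $g_{r'}$ are bi--Lipschitz equivalent, with a constant controlled by $r/r'$.

The letter $\nu$ always denotes a Euclidean unit vector. A solution $v$ of the heat equation on $M\times[-r^2,0)$, with values in a Euclidean space, is \emph{$r$--admissible} if each $\nu\cdot v(\cdot,-r^2)$ is $1$--Lipschitz for $g(-r^2)$.

\begin{LEMMA}\label{caloric}
There is $K\geq1$ such that every $r$--admissible function $v$ satisfies:
\begin{enumerate}
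\item $|\nabla v|\leq1$, and $|\nabla^\ell v|\leq C_\ell|t|^{(1-\ell)/2}$ for $\ell\geq1$ and $t\geq-r^2/2$.
\item $v(\cdot,t)$ has a uniform limit $\bar v$ as $t\to0$, and $|v(\cdot,t)-v(\cdot,-r^2)|\leq Kr$.
\end{enumerate}
Moreover,
\begin{equation}\label{distortion}
d_{g(-r^2)}\leq d_{g(t)}+2Kr\qquad\text{for }t\in[-r^2,0).
\end{equation}
\end{LEMMA}

\begin{proof}
The gradient bound follows from $(\partial_t-\Delta)|\nabla v|^2=-2|\nabla^2v|^2$. Interior estimates for $dv$ give the higher derivative bounds, and also $|\partial_tv|\leq C\min(t+r^2,|t|)^{-1/2}$. Integrating the latter gives (2). For \eqref{distortion}, apply (1) and (2) with initial value $d_{g(-r^2)}(x,\cdot)$.
\end{proof}

In particular an $r$--admissible map is $r'$--admissible for $r'\leq r$.

\inlinesubsection{The final time slice}
Let $w_r(x,z)$ be the supremum of $|\bar v(x)-\bar v(z)|$ over all $r$--admissible functions, and set
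\[
D(x,z)=\inf\big(\{r\in(0,1]\mid w_r(x,z)\leq r\}\cup\{1\}\big),\qquad \tilde B(x,\rho)=\{z\mid D(x,z)\leq\rho\}.
\]
This is a dual form of the distance of Fang--Li \cite{FL1} at the final time. The next lemma shows that it is also equivalent to the scale distance $D_R$ of \cite{GL}, for large $R$.

\begin{LEMMA}\label{metric}
$D$ is a continuous pseudometric on $M$ with the following properties.
\begin{enumerate}
\item $D\leq(d_r+2K)r$, and if $D(x,z)\leq r<1$ then $d_r(x,z)\leq3K$.
\item If $v$ is $r$--admissible and $D(x,z)<r$ then $|\bar v(x)-\bar v(z)|\leq D(x,z)$.
\item There is $n_0\geq1$ such that, for $\rho\leq1$ and $\sigma\leq1/2$, each $\tilde B(x,\rho)$ is covered by at most $\sigma^{-n_0}$ sets of $D$--diameter at most $\sigma\rho$.
\end{enumerate}
\end{LEMMA}

\begin{proof}
The pseudometrics $w_r$ are non--increasing in $r$. This gives the triangle inequality and (2). Lemma \ref{caloric} gives $|w_r-rd_r|\leq2Kr$, which implies (1) and the continuity of $D$. By (1), $\tilde B(x,\rho)$ has bounded $d_r$--diameter for $r=\rho/6K$. It is thus covered by a bounded number of sets of $d_r$--diameter at most $1$, and these have $D$--diameter at most $\rho/2$. Iterating gives (3).
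\end{proof}

We put $M_0=M/\{D=0\}$. Points with $D=0$ have the same tangent flows, up to the base point, so the strata descend to $M_0$. We will mostly work in $M$.

\inlinesubsection{Almost self--similar points}
We use the following form of the blow--up theorem \cite{Nab,EMT,MM}. There is a constant $H$ such that every tangent flow $(X,g(t),o)$, at any point of $M$, admits a function $f$ with
\begin{equation}\label{soliton}
\ric+\nabla^2f=\tfrac12g,\qquad|\nabla f|(o)\leq H\qquad\text{at }t=-1.
\end{equation}
The constant is uniform because $f$ is a limit of potentials of conjugate heat kernels, which satisfy uniform two--sided quadratic bounds \cite{MM}, \cite[Lemma 2.1]{GL}, and because $\nabla^2f$ is bounded.

\begin{DEFINITION}
In this definition all quantities refer to $g_r$.
\begin{enumerate}
\item A point $p$ is \emph{$(\eta,r)$--centered} if there is a function $f$ on $B_r(p,\eta^{-1})$ with $|\ric+\nabla^2f-g_r/2|\leq\eta$ and $|\nabla f|(p)\leq H+\eta$.
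\item $\cS^k(\eta_0)$ is the set of $x$ such that for no $r\leq\eta_0$ are there $k+1$ functions on $B_r(x,\eta_0^{-1})$ with Hessians bounded by $\eta_0$ and with orthonormal gradients at $x$.
\item For fixed $\eta_0$ and $r_*\leq\eta_0$, $E(\eta,r_*)$ is the set of $x\in\cS^k(\eta_0)$ which are $(\eta,r)$--centered for all $r\leq r_*$.
\end{enumerate}
\end{DEFINITION}

Passing to tangent flows shows that
\begin{equation}\label{exhaust}
\cS^k=\bigcup_{\eta_0>0}\cS^k(\eta_0),\qquad\cS^k(\eta_0)=\bigcup_{r_*>0}E(\eta,r_*)\quad\text{for each }\eta>0.
\end{equation}
Until Section \ref{applications} we fix $\eta_0$ and let constants depend on it.

\begin{LEMMA}\textup{(compactness)}\label{limit}
Let $\eta_i\to0$, $x_i\in E(\eta_i,r_{*,i})$ and $r_i\leq\eta_ir_{*,i}$. A subsequence of $(M,r_i^{-2}g(r_i^2t),x_i)$ converges to a flow $(X,g(t),o)$ induced by a shrinking soliton. It splits as $\R^{k'}\times X'$, where $k'\leq k$ and $X'$ splits off no line. There is a uniform constant $R_0$ such that:
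\begin{enumerate}
\item There is $X'_0\subset X'$, of $g(-1)$--diameter at most $R_0$, such that every limit of $(\eta_i,r_i)$--centered points lies in $\R^{k'}\times X'_0$.
\item If $f$ is a soliton potential for $g(-1)$ and $\nabla f(o)$ is tangent to $X'$, then the forward orbit of $o$ under $\nabla f$ stays within distance $R_0$ of $o$.
\item If $v_i$ are $r_{*,i}$--admissible, then a subsequence of $r_i^{-1}(v_i(\cdot,r_i^2t)-\bar v_i(x_i))$ converges smoothly to an affine function $v$ of $\R^{k'}$, independent of $t$. If $z_i\to z$, then $r_i^{-1}(\bar v_i(z_i)-\bar v_i(x_i))\to v(z)$.
\end{enumerate}
\end{LEMMA}

\begin{proof}
The limit exists by Hamilton's compactness theorem, and \eqref{soliton} holds for each metric $|t|^{-1}g(t)$. By forward and backward uniqueness for complete flows of bounded curvature \cite{CZ,Kot}, the flow is the one induced by the soliton $g(-1)$. The definition of $\cS^k(\eta_0)$ gives $k'\leq k$.

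Two potentials differ by a function with zero Hessian. So, up to a constant, every potential has the form $|\zeta-\zeta_0|^2/4+f'$, where $\zeta\in\R^{k'}$ and $f'$ is a fixed function on $X'$. Put $X_0'=\{|\nabla f'|\leq H\}$. The function $\mathrm{Scal}+|\nabla f'|^2-f'$ is constant, the curvature is bounded, and $f'$ grows quadratically from a minimum point with dimensional constants \cite[Lemma 2.1]{HM}. This bounds the diameter of $X_0'$ and proves (1). Let $\varphi_t$ be the diffeomorphisms of $X'$, generated by $\nabla f'$, which induce its flow. By \eqref{soliton} for $|t|^{-1}g(t)$, they map the $X'$--component of $o$ into $X_0'$. This proves (2).

In (3), Lemma \ref{caloric} gives a limit $v$ which is an ancient solution of the heat equation with $|\nabla v|\leq1$. In self--similar variables $|t|^{-1/2}v$ becomes a solution of $\partial_\tau u=\Delta_fu+u/2$, $\tau\in\R$, with $|\nabla u|\leq1$. The operator $-\Delta_f$ has discrete spectrum in $L^2(e^{-f})$. Its nonzero eigenvalues are at least $1/2$, and eigenfunctions with eigenvalue $1/2$ have zero Hessian \cite{ChZ}. The component of $u$ with eigenvalue $\mu>1/2$ is a multiple of $e^{(1/2-\mu)\tau}$. It stays bounded as $\tau\to-\infty$, so it vanishes. Hence $\nabla^2v=0$ and $\partial_tv=0$. The last assertion follows from Lemma \ref{caloric}(2), applied at rescaled times close to $0$.
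\end{proof}

\section{Quantitative splitting and interpolation}

In this section we show that, at a scale where the singular points are plentiful, the flow almost splits off $\R^k$ and polynomials in heat coordinates are controlled by their values at these points.

\inlinesubsection{Heat coordinates}
A caloric map $y$ into $\R^k$ is \emph{$c$--nondegenerate at $(q,r)$} if $|\nabla(\nu\cdot y)|(q,-r^2)\geq c$ for all $\nu$. Set $A(c)=R_0+4K/c+2K+1$.

\begin{LEMMA}\label{spine}
Let $\eta\leq\eta(c,R)$, $z\in E(\eta,r_*)$, $r\leq\eta r_*$ and $p,q\in B_r(z,R)$. Suppose that $p$ is $(\eta,r)$--centered, that $y$ is $r_*$--admissible and $c$--nondegenerate at $(q,r)$, and that
\begin{equation}\label{close}
|y(p,-r^2)-\bar y(z)|\leq4Kr.
\end{equation}
Then $d_r(p,z)\leq A(c)$ and $D(p,z)\leq A(c)r$.
\end{LEMMA}

\begin{proof}
Take a limit of counterexamples with $\eta\to0$, as in Lemma \ref{limit}. Nondegeneracy forces $k'=k$, and $y$ becomes an affine isomorphism of $\R^k$ whose inverse is $c^{-1}$--Lipschitz. The limits of $p$ and $z$ lie in $\R^k\times X'_0$, so their distance is at most $4K/c+R_0$. With Lemma \ref{metric}(1) this is a contradiction.
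\end{proof}

Note that \eqref{close} holds whenever $|\bar y(p)-\bar y(z)|\leq r$.

\inlinesubsection{Rich scales}
For a polynomial $P$ on $\R^k$, let $|P|_*$ be the largest modulus of a coefficient.

\begin{DEFINITION}
Fix $\beta\in(0,1)$, $\sigma\in(0,1/2]$ and $E\subset M$. An integer $i\geq0$ is \emph{rich} at $x\in E$ if $E\cap\tilde B(x,\sigma^i)$ cannot be covered by $\sigma^{-(k-1+\beta)}$ or fewer sets of $D$--diameter at most $\sigma^{i+1}$.

A set $Y\subset\R^k$ is \emph{$(N,\Gamma)$--norming} if $|P|_*\leq\Gamma\sup_Y|P|$ for all $P$ of degree less than $N$.
\end{DEFINITION}

\begin{LEMMA}\label{rich}
Let $\sigma\leq\sigma(\beta,c,N)$. There is $\Gamma_0=\Gamma_0(\beta,c,N,\sigma)$ such that the following holds for $R\geq1$ and $\eta\leq\eta(\beta,c,N,\sigma,R)$. Let $E\subset E(\eta,r_*)$, let $i$ be rich at $x\in E$, and suppose $\rho=\sigma^i\leq\eta r_*$.
\begin{enumerate}
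\item There is an $R\rho$--admissible map into $\R^k$ which is $\frac1{4\sqrt k}$--nondegenerate at $(x,\rho)$.
\item If $y$ is $r_*$--admissible and $c$--nondegenerate at $(x,\sigma\rho/A(c))$, then
\[
Y=\rho^{-1}\big(\bar y(E\cap\tilde B(x,\rho))-\bar y(x)\big)
\]
is an $(N,\Gamma_0)$--norming subset of the closed unit ball.
\end{enumerate}
\end{LEMMA}

\begin{proof}
(1) Take a limit of counterexamples at scale $\rho$, with $\eta\to0$. Suppose $k'<k$, and put $\sigma'=\sigma/(R_0+2K+2)$. The limits of points of $E\cap\tilde B(x,\rho)$ have their Euclidean components in a ball of radius $3K$. By Lemma \ref{limit}(1) at scale $\sigma'\rho$, their other components lie in a set of $g(-\sigma'^2)$--diameter at most $R_0\sigma'$. Cover the Euclidean ball by $C\sigma^{1-k}$ sets of diameter at most $\sigma'$. Far along the sequence this gives a cover of $E\cap\tilde B(x,\rho)$ by as many sets of $d_{\sigma'\rho}$--diameter at most $R_0+2$, hence of $D$--diameter at most $\sigma\rho$. This contradicts richness if $C\leq\sigma^{-\beta}$.

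Thus $k'=k$. Transplant the Euclidean coordinates to $M$ on slowly growing balls, undo the scaling, and extend each of them to a $2$--Lipschitz function at time $-R^2\rho^2$. Solve the heat equation and divide by $2\sqrt k$. The resulting maps are $R\rho$--admissible. By uniqueness for solutions with bounded gradient, their rescalings converge to $\zeta/(2\sqrt k)$, a contradiction.

(2) The set $Y$ lies in the unit ball by Lemma \ref{metric}(2). By Lemma \ref{spine} at scale $\sigma\rho/A(c)$, two points of $E\cap\tilde B(x,\rho)$ whose images in $Y$ are within $\sigma/A(c)$ have $D$--distance at most $\sigma\rho$. So $Y$ cannot be covered by $\sigma^{-(k-1+\beta)}$ sets of diameter $\sigma/A(c)$.

All subsets of the unit ball with this property are norming with a common constant. Otherwise there are such sets $Y_j$ and polynomials $P_j\to P$ with $|P_j|_*=1$ and $\sup_{Y_j}|P_j|\to0$. By Vitushkin's bound (see \cite{Y2}), the zero set of $P$ in the closed unit ball is covered by $C(k,N)\epsilon^{1-k}$ open balls of diameter $\epsilon$, for any $\epsilon\leq1$. These balls cover $Y_j$ for large $j$. Taking $\epsilon=\sigma/A(c)$ gives a contradiction once $C(k,N)A(c)^{k-1}\leq\sigma^{-\beta}$.
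\end{proof}

Set $\gamma=\beta/(2n_0)$. We call $i_0$ a \emph{starting index} at $x$ if, for every $i>i_0$, at least $\gamma(i-i_0)$ of the integers in $[i_0,i)$ are rich at $x$. A starting index is itself rich. Let $E^l$ be the set of $x\in E$ such that, for every $m\geq l$, at least $2\gamma m$ of the integers in $[0,m)$ are rich at $x$.

\begin{LEMMA}\label{dimension}
If $\sigma^\beta\leq1/2$ then $\dim_{\mathcal H}(E\setminus\bigcup_lE^l)\leq k-1+3\beta$. For $x\in E^l$ and every $i_*\geq1$ there is a starting index at $x$ in $[i_*,\max(l,i_*/\gamma)]$.
\end{LEMMA}

\begin{proof}
Fix a set $I$ of fewer than $2\gamma m$ integers in $[0,m)$, and let $E_I$ be the set of points whose rich indices in $[0,m)$ form $I$. A subset of $E_I$ of diameter at most $\sigma^i$ lies in $\tilde B(x,\sigma^i)$ for each of its points $x$. It can thus be divided into sets of diameter at most $\sigma^{i+1}$, at most $\sigma^{-(k-1+\beta)}$ of them if $i\notin I$ and at most $\sigma^{-n_0}$ if $i\in I$. There are at most $2^m$ sets $I$, so the union of the $E_I$ is covered by
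\[
2^m\sigma^{-m(k-1+\beta)-2\gamma mn_0}\leq\sigma^{-m(k-1+3\beta)}
\]
sets of diameter at most $\sigma^m$. A point outside $\bigcup_lE^l$ belongs to this union for infinitely many $m$, which gives the dimension bound.

The second assertion is Pliss's lemma. Let $b(m)$ be the number of rich indices in $[0,m)$, minus $\gamma m$. Then $b(i_*)\leq i_*$, and $b(m)\geq\gamma m$ for $m\geq l$. So the minimum of $b$ on $[i_*,\infty)$ is attained in the stated interval, and a minimum point is a starting index.
\end{proof}

\section{The expansion theorem}

In this section we prove that, at a point with a starting index, caloric functions have Taylor expansions along the singular set.

\begin{theorem}\label{expansion}
Let $\beta,c_0\in(0,1)$, let $J\geq2$ be an integer, and let $\sigma\leq\sigma(\beta,c_0,J)$ and $\eta\leq\eta(\beta,c_0,J,\sigma)$. Let $E\subset E(\eta,r_*)$, and let $i_0$ be a starting index at $x\in E$ with $\sigma^{i_0}\leq\eta r_*$. Let $y$ be an $r_*$--admissible map into $\R^k$ which is $c_0$--nondegenerate at $(x,\sigma^{i_0})$. Then, with $C=C(\beta,c_0,J,\sigma,i_0)$:
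\begin{enumerate}
\item $y$ is $c_0^2/4$--nondegenerate at $(x,r)$ for all $r\leq\sigma^{i_0}$.
\item For every $r_*$--admissible function $v$ there is a polynomial $P$ of degree less than $J$, with $|P|_*\leq C$, such that
\[
|\bar v(z)-\bar v(x)-P(\bar y(z)-\bar y(x))|\leq CD(x,z)^J\qquad\text{for }z\in E\cap\tilde B(x,\sigma^{i_0}).
\]
\item For every $r\leq C^{-1}$ there are vector fields $V_\nu$, linear in $\nu\in\R^k$, such that at time $-r^2$
\[
|V_\nu|\leq2,\qquad\nu\cdot dy(V_\nu)(x)\geq c_0^2/2,\qquad|\Lie_{V_\nu}g|\leq Cr^{-1/(2J)}e^{d_r(\cdot,x)}.
\]
\end{enumerate}
\end{theorem}

\inlinesubsection{Families of approximate translations}
Fix $x$ and an integer $N\geq2$. For a tensor $T$ we use the pointwise norm
\[
\|T\|_r=\sum_{\ell=0}^{2N}r^\ell|\nabla^\ell T|_{g(-r^2)}.
\]
A \emph{family of width $\rho$} is a smooth family of diffeomorphisms $\Psi_\xi$ of $M$, where $\xi\in\R^k$ and $|\xi|\leq\rho$, with $\Psi_0=\mathrm{id}$. We write $p_\xi=\Psi_\xi(x)$. The symbol $\partial$ denotes differentiation in $\tau$ along a ray $\xi=\tau\nu$, and estimates involving $\partial$ are meant along all rays. For a tensor $T$ let
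\[
T_j(\xi)=\rho^j(\Psi_\xi)_*\partial^j(\Psi_\xi^*T).
\]

\begin{DEFINITION}
The family is a \emph{$\delta$--family at scale $r$} if $g=g(-r^2)$ satisfies
\[
\|g_j(\xi)\|_r\leq\delta\,e^{jd_r(\cdot,p_\xi)}\qquad\text{on $M$, for all $\xi$ and $1\leq j\leq N$}.
\]
It \emph{controls} a caloric function $v$ if, likewise, $\|(dv)_j(\xi)\|_r\leq\sqrt\delta\,e^{jd_r(\cdot,p_\xi)}$ at time $-r^2$. Its \emph{speed} is the supremum of the $g(-r^2)$--lengths of the vector fields $\partial\Psi|_{\xi=0}$.
\end{DEFINITION}

These conditions persist when the width is reduced. They also imply that, for $\delta\leq\delta(R)$,
\begin{equation}\label{almostisom}
\|\Psi_\xi^*g-g\|_r\leq C_R\delta,\qquad|\Psi_\xi^*dv-dv|\leq C_R\sqrt\delta\qquad\text{on }B_r(x,R).
\end{equation}
Indeed, as long as $\Psi_\xi^*g\leq4g$ on this ball, the weight is at most $e^{2R}$ on its image. We can then integrate the inequalities with $j=1$ along the ray, first for the metric and then for its derivatives.

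Let $\Delta_L$ be the Lichnerowicz Laplacian and $\cB h=\operatorname{div}h-\frac12\nabla\operatorname{tr}h$. The linearization of the Ricci tensor satisfies
\begin{equation}\label{linric}
-2\ric'(h)=\Delta_Lh-\Lie_{\cB h}g.
\end{equation}
Since $\cB(\Lie_Vg)=\Delta V+\ric(V)$, every time--dependent vector field on a Ricci flow satisfies
\begin{equation}\label{lie}
(\partial_t-\Delta_L)\Lie_Vg=\Lie_{\partial_tV-\Delta V-\ric(V)}\,g.
\end{equation}

We now let a $\delta$--family evolve. Rescale the flow and the caloric functions so that $r=1$, and use the parameter $s=\xi/\rho$ in the unit ball. Solve
\begin{equation}\label{vectorheat}
\partial_tV_\alpha=\Delta V_\alpha+\ric(V_\alpha),\qquad V_\alpha(s,-1)=(\partial_{s_\alpha}\Psi_s)\circ\Psi_s^{-1}.
\end{equation}
Since $(\partial_t-\Delta)|V|^2=-2|\nabla V|^2$ for solutions of this equation, their maximal length does not increase. Let $\Psi^t_s$ be the time--one map of the vector field $\tau\mapsto\sum_\alpha s_\alpha V_\alpha(\tau s,t)$. It is smooth in $(s,t)$, and $\Psi_s^{-1}$ in \eqref{vectorheat} denotes the inverse map; at $t=-1$ the construction returns $\Psi_s$. Along the ray $s=\tau\nu$ put
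\[
V=\sum_\alpha\nu_\alpha V_\alpha,\qquad\cD=\partial_\tau+\Lie_V,\qquad h_j=\cD^jg(t),\qquad v_j=\cD^jv,\qquad G_s(t)=(\Psi^t_s)^*g(t).
\]
Then $\partial^jG_s=(\Psi_s^t)^*h_j$, and similarly for $v$. Let $\omega_s=\exp d_{g(-1)}(\cdot,p_s)$.

\begin{LEMMA}\textup{(transport)}\label{transport}
There is $C_0=C_0(n,C_I)$ with the following property. Let $\theta\leq1/4$, and let $v$ be a controlled function with $|\nabla v|\leq1$ from the rescaled time $-2$ on. Let $\delta\leq\delta(N,\theta,\ell,R)$ and $t\in[-1/2,-\theta^2]$.
\begin{enumerate}
\item For $1\leq j\leq N$, with $C=C(N,\ell)$ independent of $\theta$,
\[
|t|^{\ell/2}|\nabla^\ell h_j|\leq C\delta|t|^{-C_0}\omega_s^j,\qquad|t|^{\ell/2}|\nabla^\ell dv_j|\leq C\sqrt\delta\,\omega_s^j.
\]
\item On $B_{g(-1)}(x,R)$ the maps $\Psi_s^t$ and $\Psi_s$ are $O(\delta)$ apart, and in $C^\ell$
\[
\partial^j(G_s-g)=O(\delta)\quad(0\leq j\leq N),\qquad(\partial_t-\Delta_L)(G_s-g)=O(\delta^2).
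\]
The implied constants depend only on $N,\theta,\ell,R$.
\item $\big|\partial^j\big(v(\Psi^t_s(x),t)-v(p_s,-1)\big)\big|\leq K+\frac12$ for $0\leq j\leq N$.
\end{enumerate}
Assertion (3), and assertion (1) for $\ell\leq2$, hold for all $t\in[-1,-\theta^2]$.
\end{LEMMA}

\begin{proof}
We have $h_1=\Lie_Vg$ and $\partial_tV=\cB h_1$. By \eqref{lie}, $(\partial_t-\Delta_L)h_1=0$. Since $\Delta_L$ is natural under diffeomorphisms,
\[
(\partial_t-\Delta_L)\cD T=\cD(\partial_t-\Delta_L)T+\Lie_{\cB h_1}T+\Delta_L'[h_1]T,
\]
where $\Delta_L'[h_1]$ is the variation of $\Delta_L$ with the metric. By induction,
\[
(\partial_t-\Delta_L)h_j=\mathcal Q_j,\qquad(\partial_t-\Delta)v_j=\mathcal R_j,\qquad(\partial_t-\Delta_L)dv_j=d\mathcal R_j.
\]
Each term of $\mathcal Q_j$ is a contraction of at least two of the $h_i$, and carries either two derivatives in total or one factor $\riem$. Each term of $\mathcal R_j$ is a contraction of one $dv_i$, $i\geq0$, with at least one of the $h_i$, and carries one derivative. In every term the indices add up to $j$.

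Let $u$ solve the heat equation with $u(\cdot,-1)=\log\omega_s$. By Lemma \ref{caloric}, $\exp(ju+j^2(t+1))$ is a supersolution comparable to $\omega_s^j$. In the barrier sense,
\[
(\partial_t-\Delta)|h_j|\leq\frac{C_0}{|t|}|h_j|+|\mathcal Q_j|,\qquad(\partial_t-\Delta)|dv_j|\leq|d\mathcal R_j|.
\]
We argue by induction on $j$. Suppose that, for $i<j$, the tensors $h_i$ and $dv_i$ are $O(\delta\omega_s^i)$ and $O(\sqrt\delta\omega_s^i)$, with $2(N-i+1)$ derivatives on $[-1,-\theta^2]$ and with all derivatives away from $t=-1$. Then $\mathcal Q_j=O(\delta^2\omega_s^j)$ and $d\mathcal R_j=O(\delta\omega_s^j)$, with $2(N-j+1)$ derivatives and with all derivatives, respectively. For small $\delta$ these terms are negligible, and the maximum principle gives (1) for $\ell=0$. Applied to the differentiated equations, it bounds $2(N-j+1)$ derivatives on $[-1,-1/2]$. Interior estimates at scale $\sqrt{|t|}$ bound all derivatives away from $t=-1$, since by \eqref{distortion} the weight changes by a bounded factor on the balls involved. This proves (1).

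Let $Y_s=(\Psi^t_s)^*(\partial_t\Psi_s^t\circ(\Psi^t_s)^{-1})$. Commuting the derivatives in $t$ and $\tau$ gives
\begin{equation}\label{gauge}
Y_0=0,\qquad\partial Y_s=(\Psi_s^t)^*\partial_tV=\cB_{G_s}(\partial G_s),\qquad\partial_tG_s=-2\ric(G_s)+\Lie_{Y_s}G_s.
\end{equation}
Suppose that, up to some time, $\Psi^t_s$ and $\Psi_s$ are within $g(-1)$--distance $1$ on the ball, for all $s$. By \eqref{almostisom}, $\omega_s\circ\Psi_s^t$ is then bounded there. Integrating (1) along rays gives $G_s-g=O(\delta)$ and $Y_s=O(\delta)$, so the distance is in fact $O(\delta)$. By continuity this holds up to time $-\theta^2$. Integrating the higher derivative bounds gives the first estimate in (2). Then $Y_s=\cB(G_s-g)+O(\delta^2)$, and \eqref{linric} and \eqref{gauge} give the second.

The quantity in (3) is $|v_j(\Psi^t_s(x),t)-v_j(p_s,-1)|$. The displacement of the point contributes $O(\delta)$. The change in time contributes at most $K$ if $j=0$, by Lemma \ref{caloric}, and $O(\sqrt\delta)$ if $j\geq1$, by (1) and the equation for $v_j$.
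\end{proof}

\inlinesubsection{Passing to a smaller scale}
The factor $|t|^{-C_0}$ reflects the instability of the models. The next lemma shows that it disappears, after a change of gauge, for variations which solve the linearized soliton equation. We use the notation $d_r$, $B_r$ and $\|\cdot\|_r$ on limit flows as well.

\begin{LEMMA}\label{jacobi}
Let $(X,g(t),o)$ be a limit as in Lemma \ref{limit}, and put $d=d_{g(-1)}(\cdot,o)$, $\omega=e^d$ and $t_1=-1/4$. Let $\ric+\nabla^2f=2g$ at time $t_1$, with $\nabla f(o)$ tangent to $X'$. Let $\theta\leq1/4$, and let $h$ solve $\partial_th=\Delta_Lh$ on $[t_1,-\theta^2]$, with $h$ and each of its derivatives $O(\omega)$. Suppose that at time $t_1$ we have $\|h\|_{1/2}\leq\mu\omega$, where $\mu>0$, and
\begin{equation}\label{linsol}
\Delta_Lh=\Lie_{\nabla f}h-4h+\Lie_Ug,
\end{equation}
with $U$ and each of its derivatives $O((1+d)^2\omega)$. Then there is a compactly supported smooth vector field $W$ such that
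\[
\|h-\Lie_Wg\|_\theta\leq C(N)\mu\,e^{d_\theta(\cdot,o)}\qquad\text{at time }-\theta^2.
\]
\end{LEMMA}

\begin{proof}
Let $\varphi_t$ be the flow of $\nabla f$ for time $\frac14\log(t_1/t)$, so that $g(t)=4|t|\varphi_t^*g(t_1)$. Put
\[
\hat h(t)=4|t|\varphi_t^*h(t_1),\qquad U(t)=(4|t|)^{-1}\varphi_t^*U.
\]
By \eqref{linsol}, $(\partial_t-\Delta_L)\hat h=-\Lie_{U(t)}g(t)$. By \eqref{distortion}, $\omega\leq Ce^{d_{1/2}(\cdot,o)/2}$. By Lemma \ref{limit}(2), $d_{1/2}(\varphi_t(\cdot),o)\leq d_{\sqrt{|t|}}(\cdot,o)+R_0$, and by \eqref{distortion} the right side is at most $d_\theta(\cdot,o)+R_0+2K$. Therefore
\begin{equation}\label{selfsim}
\|\hat h(-\theta^2)\|_\theta\leq C\mu\,e^{d_\theta(\cdot,o)/2},
\end{equation}
with $C$ independent of $\theta$, and $U(t)$ is $O(\exp\frac23d_{\sqrt{|t|}}(\cdot,o))$ with all derivatives.

Solve $\partial_t\hat W=\Delta\hat W+\ric(\hat W)+U(t)$ with $\hat W(t_1)=0$. On a flow with bounded geometry, the homogeneous equation preserves a bound by an exponential of the distance at its initial time, up to a constant factor. By Duhamel's formula, $\hat W$ is $O(e^{2d_\theta(\cdot,o)/3})$ with all derivatives. By \eqref{lie} and uniqueness for solutions of exponential growth, $h=\hat h+\Lie_{\hat W}g$.

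Let $W=\chi\hat W(-\theta^2)$, where $\chi$ is a cutoff function with uniformly bounded $g_\theta$--derivatives which equals $1$ on $B_\theta(o,R)$. At time $-\theta^2$,
\[
h-\Lie_Wg=\chi\hat h+(1-\chi)h-d\chi\otimes\hat W^\flat-\hat W^\flat\otimes d\chi.
\]
The first term is bounded by \eqref{selfsim}. The others vanish on $B_\theta(o,R)$, and they are $O(e^{2d_\theta(\cdot,o)/3})$ because $\omega\leq Ce^{\theta d_\theta(\cdot,o)}$. It remains to take $R$ large.
\end{proof}

\begin{LEMMA}\textup{(inductive step)}\label{step}
Let $Q\geq1$ and $N\geq2C_0Q+1$. Let $\lambda\leq\lambda(N,\Gamma)$, $\theta=\lambda^Q$, $\delta\leq\delta(c,A,Q,N,\Gamma,\lambda)$, and let $\eta$ be small in terms of all of these. Let $x\in E(\eta,r_*)$ and $r\leq\eta r_*$. Let $\Psi$ be a $\delta$--family of width $\rho$ at scale $r$ which controls all $r_*$--admissible functions. Assume that:
\begin{itemize}
\item[i)] Some $r_*$--admissible map $y$ into $\R^k$ is $c$--nondegenerate at $(x,r)$.
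\item[ii)] There is an $(N,\Gamma)$--norming subset $\Sigma$ of the closed unit ball such that, for $s\in\Sigma$, the point $p_{\lambda\rho s}$ is within $d_r$--distance $A$ of a point of $E(\eta,r_*)$.
\end{itemize}
Then there is a $\delta$--family $\Psi'$ of width $\lambda\rho$ at scale $\theta r$ which controls all $r_*$--admissible functions. Its speed exceeds that of $\Psi$ by at most $r/(\lambda\rho)$. Moreover $d_r(p'_\xi,p_\xi)\leq1$, and for every $r_*$--admissible $v$
\begin{equation}\label{change}
\big|\partial^j\big(v(p'_\xi,-\theta^2r^2)-v(p_\xi,-r^2)\big)\big|\leq(K+1)\,r\,(\lambda\rho)^{-j},\qquad0\leq j\leq N.
\end{equation}
\end{LEMMA}

\begin{proof}
Rescale so that $r=1$ and use the notation of Lemma \ref{transport}. The constants $C$ below depend only on $N$ and $\Gamma$. We fix $\lambda$ so that $C\lambda\leq1/4$ for each of them and $\theta\leq1/(4N)$.

Suppose the lemma fails for a sequence $\delta\to0$, whose index we suppress. For each $\delta$ we may take a counterexample with $\eta$ as small as we like. We require $\eta\leq\delta^2$. By Lemma \ref{limit}(3) we may also require that $|\nabla^2y|\leq\delta^2$ at time $t_1=-1/4$ within distance $\delta^{-1}$ of $E(\eta,r_*)$. We will construct $\Psi'$ far along the sequence.

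\medskip\noindent\emph{Step 1: Linearization.}
Choose points $s_a\in\Sigma$, as many as the dimension of the space of polynomials of degree less than $N$, whose Vandermonde determinant is at least half of its supremum in modulus. The Lagrange polynomials $\pi_a$ satisfy $|\pi_a|\leq2$ on $\Sigma$, so $|\pi_a|_*\leq2\Gamma$. After passing to a subsequence, the $s_a$ and $\pi_a$ converge and the flows based at $x$ converge to $(X,g(t),o)$. By i), $k'=k$.

By Lemma \ref{transport}(2) we may assume that $\delta^{-1}(G_{\lambda s_a}-g)$ converges smoothly on $X\times[-1/2,-\theta^2]$ to a solution $h^a$ of $\partial_th=\Delta_Lh$. We may also assume that the Taylor polynomial of degree $N-1$, at $s=0$, of $s\mapsto\delta^{-1}(G_{\lambda s}-g)(-\theta^2)$ converges to a tensor--valued polynomial $P(s)$. By \eqref{almostisom} and Lemma \ref{transport}(2), $\omega_s\circ\Psi_s^t\to\omega$ uniformly in $s$. Integrating Lemma \ref{transport}(1) with $j=1$ along a ray gives
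\begin{equation}\label{first}
\nabla^\ell h^a=O(\omega)\quad\text{for all }\ell,\qquad\|h^a(t_1)\|_{1/2}\leq C\lambda\omega.
\end{equation}
Now $\lambda^N\theta^{-2C_0}\leq\lambda$, and $\omega^N\leq Ce^{d_\theta(\cdot,o)}$ by \eqref{distortion}. So the case $j=N$ and Taylor's formula along rays give, at time $-\theta^2$ and on compact sets,
\begin{equation}\label{remainder}
\big\|\partial^j\big(\delta^{-1}(G_{\lambda s}-g)-P(s)\big)\big\|_\theta\leq C\lambda e^{d_\theta(\cdot,o)}+o(1),\qquad0\leq j\leq N,\quad|s|\leq1.
\end{equation}
Here and in Step 3, $\partial$ acts on $s$.

\medskip\noindent\emph{Step 2: Each $h^a$ satisfies \eqref{linsol}.}
We work at time $t_1$. Since $x$ is centered at scale $1/2$, there is a function $f$ near $x$ with $\ric+\nabla^2f-2g=o(\delta)$ and with bounded gradient at $x$. By adding a bounded linear combination of the components of $y$, we arrange that $\nabla f(x)$ is orthogonal to their gradients. A subsequence of $f-f(x)$ converges in $C^1$ to a potential as in Lemma \ref{jacobi}.

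Write $\psi=\Psi^{t_1}_{\lambda s_a}$ and $G=\psi^*g$. By ii), there is a similar function $f^a$ on large balls around $\psi(x)$. By Lemma \ref{transport}(1), $d(y\circ\psi)-dy\to0$. So we can choose bounded $b\in\R^k$ such that, for
\[
F=(f^a+b\cdot y)\circ\psi,\qquad q=F-f,
\]
the vector $\nabla q(x)$ is orthogonal to the gradients of the components of $y$. On compact sets $dF$ is bounded and
\begin{equation}\label{second}
\ric(G)+\nabla^2_GF-2G=o(\delta).
\end{equation}
As $G-g=O(\delta)$, subtracting the equation for $f$ gives $\nabla^2q=O(\delta)$ on compact sets.

We claim that $\nabla q(x)=O(\delta)$. Otherwise, along a subsequence, the Hessian of $q/|\nabla q(x)|$ tends to zero on compact sets. Together with the components of $y$, orthonormalized at $x$, this function contradicts $x\in\cS^k(\eta_0)$.

Hence a subsequence of $\delta^{-1}(q-q(x))$ converges to a function $\dot q$, and \eqref{second} becomes
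\[
\ric'(h^a)+\tfrac12\Lie_{\nabla f}h^a-\tfrac12\Lie_{h^a(\nabla f)}g+\nabla^2\dot q-2h^a=0.
\]
By \eqref{linric} this is \eqref{linsol}, with $U=\cB h^a-h^a(\nabla f)+\nabla\dot q$. The gradient of $f$ grows at most linearly and its higher derivatives are bounded. So the equation and \eqref{first} show that $\nabla^2\dot q$ is $O((1+d)\omega)$ with all derivatives, and $U$ has the required growth.

\medskip\noindent\emph{Step 3: The new family.}
Lemma \ref{jacobi} gives compactly supported $W^a$ with $\|h^a-\Lie_{W^a}g\|_\theta\leq C\lambda e^{d_\theta(\cdot,o)}$. By \eqref{remainder}, $P(s_a)-h^a$ obeys the same bound. Set
\[
W(s)=\sum_a(\pi_a(s)-\pi_a(0))W^a.
\]
Since $P=\sum_a\pi_aP(s_a)$, we obtain
\begin{equation}\label{interp}
\|\partial^j(P(s)-\Lie_{W(s)}g)\|_\theta\leq C\lambda e^{d_\theta(\cdot,o)},\qquad1\leq j\leq N.
\end{equation}
Transplant the $W^a$ to $M$, let $\chi_s$ be the time--one map of $-\delta W(s)$, and define
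\[
\Psi'_{\lambda\rho s}=\Psi^{t}_{\lambda s}\circ\chi_s,\qquad t=-\theta^2,\quad|s|\leq1.
\]
Let $\Omega=B_\theta(x,R)$, where $R$ is fixed along the sequence and is so large that the $W^a$ have compact support in $\Omega$. On $\Omega$, by Lemma \ref{transport}(2),
\[
\partial^j(\chi_s^*G_{\lambda s})=\partial^j\big(G_{\lambda s}-\delta\Lie_{W(s)}g\big)+O(\delta^2).
\]
By \eqref{remainder} and \eqref{interp}, its norm is at most $(C\lambda+o(1))\delta e^{d_\theta(\cdot,x)}$. Similarly, Lemma \ref{transport}(1) gives $\|\partial^j(\Psi'^*dv)\|_\theta\leq C\lambda\sqrt\delta e^{d_\theta(\cdot,x)}+O(\delta)$ on $\Omega$, uniformly in $v$. On every fixed ball around $x$, $\Psi'^*g-g$ tends to zero smoothly. So the inequalities required of $\Psi'$ hold on $\Psi'_\xi(\Omega)$.

Outside $\Psi'_\xi(\Omega)$ we have $d':=d_\theta(\cdot,p'_\xi)\geq R-1$, and the new tensors are $\lambda^jh_j$ and $\lambda^jdv_j$. By Lemma \ref{transport}(1) and \eqref{distortion}, their norms are at most $C\delta\theta^{-2C_0}e^{j\theta d'}$ and $C\sqrt\delta e^{j\theta d'}$. These are less than $\delta e^{jd'}$ and $\sqrt\delta e^{jd'}$ if $R$ is large.

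Finally, $\chi_s$ differs from the identity by $O(\delta)$, with all derivatives. The bound on the speed thus follows from the maximum principle for \eqref{vectorheat}. The bound on $d_r(p'_\xi,p_\xi)$ and \eqref{change} follow from Lemma \ref{transport}(2) and (3). This contradicts the choice of the sequence.
\end{proof}

\inlinesubsection{Iteration}
We now apply Lemma \ref{step} along a sequence of rich scales.

\begin{proof}[Proof of Theorem \ref{expansion}]
\emph{Step 1: The constants.}
Set $c=c_0^2/8$, $A=A(c)$ and $B=2/c_0^2$. Take integers $Q\geq2J/\gamma$ and $N\geq\max(J,2C_0Q+1)$, and then $\sigma$ and $\Gamma_0$ as in Lemma \ref{rich}. Let $L$ be the matrix $\langle\nabla y_\alpha,\nabla y_{\alpha'}\rangle(x,-\sigma^{2i_0})$, so that $c_0^2\leq L\leq1$.

Choose $\kappa\leq\min(c_0^2/4,\sigma/(AB))$ and $\Gamma$, depending only on $N,\Gamma_0,c_0,\sigma$, with the following property. If a subset $Y$ of the unit ball is $(N,\Gamma_0)$--norming, then moving each point of $(BL)^{-1}Y$ by at most $2\kappa/c_0^2$ gives an $(N,\Gamma)$--norming set. Fix $\lambda=\sigma^b$, with $b$ an integer, small enough for Lemma \ref{step}, and let $\theta=\lambda^Q$.

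Let $i_{m+1}$ be the least rich index which is at least $i_m+b$, and put
\[
\rho_m=B\sigma^{i_m},\qquad r_m=\theta^mr_0.
\]
There are at most $bm$ rich indices in $[i_0,i_m)$, so $i_m-i_0\leq bm/\gamma$. Hence
\begin{equation}\label{scales}
\rho_{m+1}\leq\lambda\rho_m,\qquad\rho_m\geq\rho_0\lambda^{m/\gamma},\qquad\frac{r_m}{\rho_{m+1}^j}\leq\frac{r_0}{\rho_0^j}\lambda^{(m-1)J/\gamma}\quad(0\leq j\leq J).
\end{equation}
Fix the ratio $r_0/\rho_0$ so small that \eqref{scales} implies
\begin{equation}\label{sum}
(K+1)\sum_{m\geq0}\frac{r_m}{\rho_{m+1}}\leq\frac\kappa2.
\end{equation}
We choose $\delta$, and then $\eta$, last. They do not depend on $m$, $x$ or $i_0$.

\medskip\noindent\emph{Step 2: The families.}
We construct $\delta$--families $\Psi^m$ of width $\rho_m$ at scale $r_m$ which control all $r_*$--admissible functions. Each $\Psi^{m+1}$ is obtained by applying Lemma \ref{step} to $\Psi^m$, restricted to width $\rho_{m+1}/\lambda$. Write $U^v_m(\xi)=v(p^m_\xi,-r_m^2)$.

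Let $\Psi^0_\xi$ be the time--one map of $\nabla(\xi\cdot y)(\cdot,-r_0^2)$. Its speed is at most $1$, and $T_j=\rho_0^j\Lie_V^jT$ with $V=\nabla(\nu\cdot y)$. By Lemma \ref{caloric}, $\|g_j\|_{r_0}$ and $\|(dv)_j\|_{r_0}$ are bounded on $M$ in terms of $N$ and $\rho_0/r_0$. So the required weighted inequalities hold outside a fixed ball $B_{r_0}(x,R)$. Inside it they hold for small $\eta$, by Lemma \ref{limit}(3). The same lemma gives $|\partial U_0^y-L\nu|\leq\kappa/2$, and shows that $y$ is $c_0^2/4$--nondegenerate at $(x,r)$ for $r\in[r_0,\sigma^{i_0}]$.

Suppose that $\Psi^0,\dots,\Psi^m$ have been constructed. By \eqref{change} and \eqref{sum}, their speeds are at most $2$ and
\begin{equation}\label{derivative}
|\partial U^y_m-L\nu|\leq\kappa.
\end{equation}
Evolve the vector fields $V_\nu=\partial\Psi^m|_{\xi=0}$ by \eqref{vectorheat}. By \eqref{derivative} and Lemma \ref{transport} with $j=1$, at each time $-r^2$ with $r\in[r_{m+1},r_m]$ we have
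\begin{equation}\label{fields}
|V_\nu|\leq2,\qquad\nu\cdot dy(V_\nu)(x)\geq c_0^2-2\kappa\geq c_0^2/2,\qquad|\Lie_{V_\nu}g|\leq C\rho_m^{-1}e^{d_r(\cdot,x)}.
\end{equation}
Thus $y$ is $c_0^2/4$--nondegenerate at $(x,r)$ for all $r\in[r_{m+1},\sigma^{i_0}]$.

Next we claim that, for $z\in E\cap\tilde B(x,\sigma^{i_0})$ and $|\xi|\leq\rho_m$,
\begin{equation}\label{track}
|U_m^y(\xi)-\bar y(z)|\leq4Kr_m\quad\Longrightarrow\quad d_{r_m}(p^m_\xi,z)\leq A.
\end{equation}
We first show that $d_{r_m}(p^m_\xi,z)\leq R$ for a constant $R$ independent of $m$, $\delta$ and $\eta$. For $m=0$ this holds because $\rho_0/r_0$ is fixed. For $m\geq1$, \eqref{change} gives
\[
|U^y_{m-1}(\xi)-\bar y(z)|\leq(4K\theta+K+1)r_{m-1}\leq4Kr_{m-1}.
\]
By induction $d_{r_{m-1}}(p^m_\xi,z)\leq A+1$, and the bound follows because $\theta$ is fixed. By \eqref{almostisom}, $y$ is $c$--nondegenerate at $(p^m_\xi,r_m)$. Pushing forward the potential at $x$ shows, again by \eqref{almostisom}, that $p^m_\xi$ is $(\eta(c,R),r_m)$--centered if $\delta$ and $\eta$ are small. Lemma \ref{spine} now proves \eqref{track}.

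Let $\sigma^{i_{m+1}}\leq a\leq\sigma^{i_m}$ and $z\in E\cap\tilde B(x,a)$. By \eqref{derivative} and \eqref{sum}, the map $\mathcal E(\xi)=U_m^y(\xi)-\bar y(x)-L\xi$ satisfies
\[
|\mathcal E|\leq\kappa Ba+Kr_m\leq2\kappa Ba\qquad\text{on }\{|\xi|\leq Ba\}.
\]
So $\xi\mapsto L^{-1}(\bar y(z)-\bar y(x)-\mathcal E(\xi))$ maps this ball to itself. Brouwer's theorem and \eqref{track} give a point $\xi(z)$ with
\begin{equation}\label{param}
|\xi(z)|\leq Ba,\qquad|\xi(z)-L^{-1}(\bar y(z)-\bar y(x))|\leq\frac{2\kappa Ba}{c_0^2},\qquad d_{r_m}(p^m_{\xi(z)},z)\leq A.
\end{equation}
Take $a=\sigma^{i_{m+1}}$. The index $i_{m+1}$ is rich and $\sigma a/A\geq r_m$, so Lemma \ref{rich}(2) applies. By the choice of $\kappa$, the set $\Sigma=\{\xi(z)/\rho_{m+1}\}$ is $(N,\Gamma)$--norming. The hypotheses of Lemma \ref{step} hold, and we obtain $\Psi^{m+1}$.

This proves (1). Assertion (3) follows from \eqref{fields}, since $\rho_m/\rho_0\geq(r_m/r_0)^{1/(2J)}$.

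\medskip\noindent\emph{Step 3: The expansion.}
Normalize $\bar v(x)=0$ and $\bar y(x)=0$. Constants may now depend on $i_0$. The radial derivatives of $U_0^v$ up to order $J$ are bounded by Lemma \ref{caloric}. By \eqref{change} and \eqref{scales},
\[
|\partial^j(U^v_{m+1}-U^v_m)|\leq C\lambda^{mJ/\gamma},\qquad0\leq j\leq J.
\]
So $\partial^JU^v_m$ is uniformly bounded, and the Taylor polynomials of degree $J-1$ of $U^v_m$ at $0$ converge, at the rate $\lambda^{mJ/\gamma}$, to a polynomial $T^v$ with $T^v(0)=0$ and $|T^v|_*\leq C$. Both $r_m$ and $\lambda^{mJ/\gamma}$ are at most $C\rho_{m+1}^J$. Therefore
\[
|U^v_m(\xi)-T^v(\xi)|\leq C(|\xi|^J+\rho_{m+1}^J).
\]
Given $z$ with $a=D(x,z)>0$, choose $m$ with $\sigma^{i_{m+1}}\leq a\leq\sigma^{i_m}$ and $\xi=\xi(z)$ as in \eqref{param}. Then $|\bar v(z)-U_m^v(\xi)|\leq(A+K)r_m$. Applying this also to $y$, we get
\[
\bar v(z)=T^v(\xi)+O(a^J),\qquad\bar y(z)=T^y(\xi)+O(a^J),\qquad|\xi|\leq Ba.
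\]
By \eqref{derivative}, $|dT^y(0)-L|\leq\kappa$, so $T^y$ has an inverse with bounded derivatives on a ball of controlled size. Let $P$ be the Taylor polynomial of degree $J-1$ of $T^v\circ(T^y)^{-1}$ at $0$. This proves (2) for small $a$. For the other values of $a$ we enlarge $C$.
\end{proof}

\section{Applications of the expansion theorem}\label{applications}

\inlinesubsection{The exceptional set and the rate of splitting}
Let $c_1=1/(4\sqrt k)$ and $c_2=c_1^2/8$. Let $\eta_0$, $\beta$ and $r_*\leq\eta_0$ range over $\{1/2,1/3,\dots\}$, and let $J_0$ range over the positive integers. Given $\eta_0,\beta,J_0$, make the following choices.
\begin{itemize}
\item Take an integer $J\geq J_0+(J_0+1)/(2\gamma)$.
\item Take $\sigma$ with $\sigma^\beta\leq1/2$, and then $\eta'$, small enough for Theorem \ref{expansion} with both $c_0=c_1$ and $c_0=c_2$. We also take $\sigma$ small enough for Lemma \ref{rich} with $c=c_2$ and $N=J$.
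\item Take $\eta\leq\eta'$ small enough for that instance of Lemma \ref{rich} with $R=1/\eta'$. We also take it small enough for Lemma \ref{spine}, with $c=c_2$ and with $R$ so large that $D\leq2A(c_2)r<1$ implies $d_r<R$.
\end{itemize}
For $E=E(\eta,r_*)$ put $Z(\eta_0,J_0,\beta,r_*)=E\setminus\bigcup_lE^l$. Let $Z^k$ be the image in $M_0$ of
\[
\bigcup_{\eta_0,J_0}\ \bigcap_\beta\ \bigcup_{r_*}Z(\eta_0,J_0,\beta,r_*).
\]
By Lemma \ref{dimension}, $\dim_{\mathcal H}Z^k\leq k-1$. By \eqref{exhaust}, for each $J_0$ the countably many sets $E^l$ associated with $J_0$ cover $\cS^k\setminus Z^k$.

For each rational $r\in(0,1)$, choose a countable set of $r$--admissible maps into $\R^k$ whose initial values are $C^1$--dense among the smooth admissible initial values. Let $\mathcal F$ be the union of these sets, and let $r_\phi$ be the scale attached to $\phi\in\mathcal F$. Put
\[
\mathcal G_\phi=\{x\mid\phi\text{ is $c_2$--nondegenerate at $(x,r)$ for all }r\leq r_\phi\}.
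\]

\begin{LEMMA}\label{charts}
The sets $\mathcal G_\phi$, $\phi\in\mathcal F$, cover $\cS^k\setminus Z^k$.
\end{LEMMA}

\begin{proof}
Let $x\in E^l$, and take a starting index with $\sigma^{i_0}\leq\eta r_*$. Put $r_*'=\sigma^{i_0}/\eta'\leq r_*$. Lemma \ref{rich}(1) gives an $r_*'$--admissible map $y$ which is $c_1$--nondegenerate at $(x,\sigma^{i_0})$. Since $E\subset E(\eta',r_*')$, Theorem \ref{expansion}(1) shows that $y$ is $2c_2$--nondegenerate at $x$ at all smaller scales. Choose $\phi\in\mathcal F$ with $r_\phi<\sigma^{i_0}$ and $|\nabla(\phi-y)|\leq c_2$ at time $-r_\phi^2$. This inequality persists at later times, so $x\in\mathcal G_\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Choose $\phi$ with $x\in\mathcal G_\phi$. By Lemma \ref{limit}(3), the rescalings of $\phi$ subconverge on each tangent flow to $k$ independent affine functions, which split off $\R^k$. Given $\epsilon$, take $J_0\geq1/\epsilon$ and a corresponding set $E^l$ containing $x$. Apply Theorem \ref{expansion}(3) with $y=\phi$, $c_0=c_2$, $\min(r_*,r_\phi)$ in place of $r_*$, and a large starting index.
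\end{proof}

\inlinesubsection{Smooth patches}
It remains to check the compatibility conditions of Whitney's extension theorem \cite{Whi}.

\begin{proof}[Proof of Theorem \ref{main}]
(1) Fix an order $J_0$. By Lemma \ref{charts}, it suffices to show that every set $\mathcal K\subset E^l\cap\mathcal G_\phi$ of sufficiently small diameter has as its closure in $M_0$ a $C^{J_0}$ patch with chart $\phi$.

Let $x,x'\in\mathcal K$ and $a=D(x,x')>0$. If $|\bar\phi(x)-\bar\phi(x')|\leq a/(2A(c_2))$, then Lemma \ref{spine} at the scale $a/(2A(c_2))$ gives $a\leq a/2$. Together with Lemma \ref{metric}(2), this shows that $\bar\phi$ is bi--Lipschitz on $\mathcal K$.

Let $v$ be caloric. After multiplication by a constant it is $r_*'$--admissible for some $r_*'\leq\min(r_*,r_\phi)$. By Lemma \ref{dimension}, each $x\in\mathcal K$ has a starting index with $\sigma^{i_0}\leq\eta r_*'$, and $i_0$ is bounded independently of $x$. Theorem \ref{expansion}(2) gives polynomials $P_x$ of degree less than $J$, with uniformly bounded coefficients, such that
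\begin{equation}\label{taylor}
|\bar v(z)-P_x(\bar\phi(z))|\leq CD(x,z)^J\qquad\text{for }x\in\mathcal K,\ z\in E\cap\tilde B(x,C^{-1}).
\end{equation}
Suppose that $a=D(x,x')$ is small, and let $\sigma^{m+1}<a\leq\sigma^m$. As $x\in E^l$, there is a rich index $i$ at $x$ with $2\gamma m-1\leq i<m$. Then $\rho=\sigma^i$ satisfies $a\leq\rho\leq Ca^{2\gamma}$. By \eqref{taylor}, $|P_x-P_{x'}|\leq C\rho^J$ on $\bar\phi(E\cap\tilde B(x,\rho))$. By Lemma \ref{rich}(2) and the choice of $J$,
\[
|\nabla^\ell(P_x-P_{x'})|(\bar\phi(x))\leq C\rho^{J-\ell}\leq Ca^{J_0+1}\leq C|\bar\phi(x)-\bar\phi(x')|^{J_0+1},\qquad0\leq\ell\leq J_0.
\]
For the remaining pairs the final bound holds after enlarging $C$. So the $J_0$--jets of $P_x$ at $\bar\phi(x)$ satisfy Whitney's conditions uniformly, and they extend to the closure of $\bar\phi(\mathcal K)$. Whitney's theorem gives $F\in C^{J_0}(\R^k)$ with $\bar v=F\circ\bar\phi$ on the closure of $\mathcal K$.

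(2) The set $Z^k$ is $\mathcal H^k$--null. By (1), it suffices to treat a set $\mathcal K\subset(\cS^k\setminus Z^k)\cap\mathcal G_\phi$ on which $\bar\phi$ is bi--Lipschitz. We identify its closure with a compact subset of $\R^k$ by means of $\bar\phi$. For each $J_0$, the proof of (1) covers $\mathcal K$ by countably many $C^{J_0}$ patches $\mathcal K_{J_0,i}\subset\overline{\mathcal K}$ with this same chart. The Borel set $Y=\bigcap_{J_0}\bigcup_i\mathcal K_{J_0,i}$ contains $\mathcal K$.

Let $\epsilon>0$. For each $J_0$ choose finitely many disjoint compact sets, each contained in some $\mathcal K_{J_0,i}$, whose union $Y_{J_0}$ covers $Y$ up to Lebesgue measure $2^{-J_0}\epsilon$. Let $Y'=\bigcap_{J_0}Y_{J_0}$, and let $Y''$ be the support of Lebesgue measure restricted to $Y'$. Then $Y\setminus Y''$ has measure at most $\epsilon$.

For every caloric $v$ and every $J_0$, a partition of unity gives a $C^{J_0}$ extension of $\bar v|_{Y'}$. Two $C^{J_0}$ functions which agree on $Y'$ have the same $J_0$--jets almost everywhere on $Y'$, and hence everywhere on $Y''$. The extensions therefore define a Whitney jet of infinite order on $Y''$, and $\bar v|_{Y''}$ has a smooth extension. Thus $Y''$ is a $C^\infty$ patch. Letting $\epsilon\to0$ along a sequence completes the proof.
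\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The map $\bar\Phi$ is Lipschitz, so it preserves $\mathcal H^k$--null sets. On a $C^\infty$ patch, $\bar\Phi=F\circ\bar\phi$ with $F$ smooth. The image of the open set where $F$ is an immersion is a countable union of smooth $k$--dimensional submanifolds. By the area formula, the image of its complement is $\mathcal H^k$--null.
\end{proof}

\end{document}
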